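# Asymptotic completeness fails in gapped quantum spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit translation-invariant, finite-range, gapped spin chain with a product ground state and isolated, analytic, non-flat mass shells whose scattering operator is not unitary. It has incoming three-particle Haag–Ruelle states that are orthogonal to all outgoing scattering states, including those containing bound states. We construct a new scattering channel, in which one particle bounces forever between two others that recede ballistically. Araki–Haag detectors have no strong limit on this channel. Both results persist under all small finite-range perturbations that preserve the order of the particles. In a second chain, even the time-averaged expectation value of one detector diverges.

## 1. Introduction

Haag–Ruelle theory for gapped spin systems [BDN] constructs states that consist of freely moving particles at large times. It leaves two questions, which motivate [D].

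1. *Asymptotic completeness.* Is every state of this form? In particular, is the scattering operator unitary?
2. *Convergence of detectors.* Let $B$ be almost local and energy decreasing. Do the Araki–Haag detectors [AH]
$$C_t=\sum_x h(x/t)\,\tau_{(t,x)}(B^*B)\tag{1}$$
and their products converge on all states of bounded energy?

**Previous results.** For quadratic kinetic energy and short-range potentials, $N$-body completeness is a theorem of Sigal–Soffer [SS] and Graf [Gr]. Yafaev's counterexamples [Y] use long-range potentials. On lattices, completeness results are known for two particles [GS, AB]. Breeling and Soffer [BS] treat a special dispersive three-body model in the continuum at negative energies. The general problem for three or more particles with non-quadratic dispersion is listed as open in [BDN, §7.2], [D] and [K]. The obstructions discussed there are pairs of charged particles and generalised free fields. Neither plays a role below.

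Detectors converge on scattering states [AH]. Dybalski–Gérard [DG] and Dybalski [D] proved strong convergence of suitable products of detectors on all states in certain spectral subspaces. The theorem of [D] requires each $\operatorname{supp}h_i$ to contain the group velocities selected by $B_i$, and leaves open the case where these sets are disjoint. Kruse [K] proved strong convergence of a single detector in relativistic theories, essentially below the three-particle threshold.

**What is new.** For gapped spin systems, both questions have a negative answer, already for three particles (Theorems A and B). The failure holds on an open set of finite-range Hamiltonians for impenetrable particles. Theorem C shows that weak and time-averaged convergence of detectors can fail too.

**Mechanism.** A lattice particle near the centre of its band behaves like a photon between receding mirrors (cf. [Mo]). Each reflection moves its momentum closer to the band centre, where its speed is maximal, so it never stops catching up with the mirrors. The momenta approach an attracting periodic orbit. This resembles the chess-billiard attractors of internal waves [ML, CS, DWZ], but we use no results from that theory.

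We use two standard tools: non-stationary phase [RS, Theorem XI.14], and the fact that almost local observables remain almost local after smearing with Schwartz functions [BDN].

## 2. Model and results

### The chain

Each site of $\mathbb Z$ carries $\mathbb C^4$, with basis $\circ$ (empty) and $1,2,3$ (three species). The Hilbert space $\mathcal H$ has as orthonormal basis the configurations with finitely many occupied sites. The empty configuration is $\Omega$, and $P$ is the total momentum, with values in $\mathbb T=\mathbb R/2\pi\mathbb Z$. The *word* of a configuration is its sequence of species, read from left to right.

Set $(m_1,m_2,m_3)=(100,130,160)$ and
$$\omega_1^0(k)=\tfrac25\sin2k+\tfrac1{10}\sin4k,\qquad \omega_2^0(k)=\sin k,\qquad \omega_3^0(k)=\tfrac1{10}\sin 2k .$$
Write $\omega_i^0(k)=\sum_n\omega_{i,n}e^{ink}$. The Hamiltonian $H_0$ is the total mass plus hopping terms. A particle of species $i$ hops from $x+n$ to $x$ with amplitude $\omega_{i,n}$, provided $x$ and all sites in between are empty.

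Fix $R\ge5$. Let $\eta$ be any Hermitian operator on $R$ consecutive sites that preserves the word on those sites and annihilates the empty configuration. Put
$$H=H_0+\sum_x\tau_x(\eta).$$
This allows changes of the dispersion relations, correlated hopping, and two- and many-body interactions. The operator $H$ preserves words.

Assume $R\|\eta\|\le1$. On $N$-particle states, $H$ then differs from the total mass by at most $2N$ in norm. So the energy-momentum spectrum consists of:

- the simple eigenvalue $0$;
- three isolated mass shells $m_i+\omega_i(k)$;
- a part with energy at least $196$.

The $\omega_i$ are trigonometric polynomials that tend to $\omega_i^0$ as $\eta\to0$. For small $\eta$, each shell therefore fits the framework of [BDN] and [D, §2].

### Scattering states

We use a deliberately generous definition. A *cluster* is a vector $\phi$ with a definite nonempty word such that $H\phi=\Sigma(P)\phi$ for some Borel function $\Sigma$. Clusters include the elementary particles and all bound states, isolated or embedded.

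For two configurations, let $c\times c'$ be their union if their occupied sites are disjoint, and $0$ otherwise. The bilinear extension of this product is bounded for bounded particle numbers. Let $\mathcal H^{\rm out}$ be the closed span of $\Omega$ and of all weak limit points, as $t\to+\infty$, of
$$e^{itH}\big(e^{-itH}\phi_1\times\dots\times e^{-itH}\phi_n\big),\qquad \phi_1,\dots,\phi_n\text{ clusters}.\tag{2}$$
It contains all outgoing Haag–Ruelle states built from any mass shells (Lemma 1).

### Detectors

Fix a species $i$ and a function $g(k)=\sum_yg_ye^{iky}$ in $C^\infty(\mathbb T)$. Set
$$b=\sum_yg_y\,|\circ\rangle\langle i|_y,\qquad B=\int\kappa(s)\,e^{isH}be^{-isH}\,ds .$$
Here $\kappa$ is a Schwartz function such that $\int\kappa(s)e^{is\lambda}ds$ equals $1$ near $\{|\lambda+m_i|\le10\}$ and vanishes for $|\lambda+m_i|\ge11$.

The operator $B$ is almost local and energy decreasing. The energy-momentum transfer of $B^*$ lies in $[m_i-11,m_i+11]\times\operatorname{supp}g$, so $B^*$ is a creation operator for the $i$-th shell. For $h\in C_c^\infty(\mathbb R)$, we write $C_t(i,g,h)$ for the detector (1).

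### Results

Let $\mathcal H_I$ be the spectral subspace of $H$, in the sector with word $123$, for the interval $I=(389.9,\,390.1)$. For every $R\ge5$ there is $\delta_R>0$ such that Theorems A and B hold whenever $\|\eta\|<\delta_R$.

**Theorem A.** *$\mathcal H_I$ contains an infinite-dimensional space of incoming three-particle Haag–Ruelle states that is orthogonal to $\mathcal H^{\rm out}$. Hence asymptotic completeness fails, and the scattering operator has an infinite-dimensional kernel.*

**Theorem B.** *There is an infinite-dimensional closed subspace $\mathcal H_{\rm b}\subset\mathcal H_I$, invariant under space-time translations, with the following properties.*

*(a) The joint spectral measure of $(H,P)$ is absolutely continuous on $\mathcal H_{\rm b}$, and $\mathcal H_{\rm b}\perp\mathcal H^{\rm out}$.*

*(b) For every state in $\mathcal H_{\rm b}$ and every $L$, the probability that two particles are within distance $L$ tends to $0$ as $t\to+\infty$.*

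*(c) If $h$ is not constant on $[-\frac1{10},\frac1{10}]$, then $C_t(2,1,h)\Psi$ has no norm limit for any nonzero $\Psi\in\mathcal H_{\rm b}$. In particular, particle $2$ has no asymptotic velocity.*

*(d) There are detectors $C_{i,t}=C_t(i,g_i,h_i)$, with the $g_i$ disjointly supported and the $h_i$ supported in disjoint intervals, such that $C_{1,t}C_{2,t}C_{3,t}\Psi$ has no norm limit for any nonzero $\Psi\in\mathcal H_{\rm b}$.*

The space $\mathcal H_{\rm b}$ is the range of an explicit isometric wave operator. Formula (11) gives the asymptotics of all the detectors $C_t(i,g,h)$ on it.

The triple in (d) is $\Delta$-admissible in the sense of [D] for $\Delta=(356,424)\times\mathbb T$, if each $B_i$ is allowed its own mass shell. The only other hypothesis of [D, Theorem 4.1] that it violates is that $\operatorname{supp}h_2$ contain the group velocities selected by $B_2$. The two sets are disjoint. So, with several species, convergence is false in the case left open there.

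**Theorem C.** *There is a translation-invariant, finite-range, gapped spin chain with a product ground state and an isolated mass shell $100-\cos k$, a creation operator $B^*$ for this shell, and a unit vector $\Psi$ of bounded energy, such that for every real $h\in C_c^\infty(\mathbb R)$ with $h(0)=1$,*
$$\liminf_{t\to\infty}\langle\Psi,C_t\Psi\rangle=0,\qquad\limsup_{t\to\infty}\langle\Psi,C_t\Psi\rangle=\tfrac12 .$$
*The averages $T^{-1}\int_0^T\langle\Psi,C_t\Psi\rangle\,dt$ also diverge.*

Unlike the first model, the chain in Theorem C also has a flat band.

## 3. Preliminaries

**Lemma 1.** *Outgoing Haag–Ruelle states belong to $\mathcal H^{\rm out}$.*

*Proof.* Such a state is the limit of $e^{itH}A_{1,t}\cdots A_{n,t}\Omega$, where $A_{i,t}=\sum_xg_{i,t}(x)\tau_x(B_i^*)$. The $B_i^*$ are almost local creation operators, and the $g_{i,t}$ are wave packets with disjoint velocity supports. We have $A_{i,t}\Omega=e^{-itH}\phi_i$, and each word component of $\phi_i$ is a cluster.

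By non-stationary phase and almost locality, the $A_{i,t}$ differ by $O(|t|^{-\infty})$ from operators of norm $O(|t|)$ with pairwise disjoint supports. Since $\Omega$ is a product vector, in each $N$-particle subspace
$$A_{1,t}\cdots A_{n,t}\Omega=e^{-itH}\phi_1\times\dots\times e^{-itH}\phi_n+O(|t|^{-\infty}).\tag{3}$$
So each $N$-particle component of the state is the limit of a finite sum of bounded vectors of the form (2). Along a subsequence, every summand converges weakly. ∎

**Action of the detectors.** On states with at most three particles, $b$ transfers energy in $[-m_i-10,-m_i+10]$. Hence $B^*B=b^*b$ on these states. Regard a state with one particle of each species as a function of $x=(x_1,x_2,x_3)\in\mathbb Z^3$, and let $D=(D_1,D_2,D_3)$ be the momenta. On such states,
$$C_t(i,g,h)=e^{itH}\,1_{\ne}\;\bar g(D_i)\,h(x_i/t)\,g(D_i)\,e^{-itH},\tag{4}$$
where $1_{\neq}$ restricts to distinct positions. These operators are uniformly bounded in $t$.

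**The sector 123.** This sector is $\ell^2(X)$ with $X=\{x\in\mathbb Z^3:x_1<x_2<x_3\}$. Until §6 we subtract the total mass in each sector, so that $I=(-\frac1{10},\frac1{10})$. Put
$$\varepsilon(k)=\omega_1(k_1)+\omega_2(k_2)+\omega_3(k_3),\qquad v=\nabla\varepsilon .$$
No interaction term involves two particles at distance $R$ or more. This gives two facts.

- **(H1)** If both gaps $x_2-x_1$ and $x_3-x_2$ are at least $R$, then $(H\psi)(x)=(\varepsilon(D)\psi)(x)$.
- **(H2)** If one gap is at least $R$, then at $x$ the operator $H$ acts as the Hamiltonian of the remaining pair plus the free Hamiltonian of the distant particle.

**Pairs.** Consider distinct species $i,i'$ at positions $x<x'$. On functions $e^{iQx}\varphi(x'-x)$, the pair Hamiltonian acts as a Hermitian matrix $H_Q(r,r')$, $r,r'\ge1$, of bandwidth less than $R$. It depends smoothly on $(Q,\eta)$. For $r\ge R$,
$$(H_Q\varphi)(r)=\sum_ne_n\varphi(r+n),\tag{5}$$
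where the Laurent polynomial $e(z)=\sum_ne_nz^n$ is given by $e(e^{i\xi})=\omega_i(Q-\xi)+\omega_{i'}(\xi)$. For real $\lambda$, the zeros of $e-\lambda$ are symmetric under $z\mapsto1/\bar z$.

If $\eta=0$, then (5) holds for all $r\ge1$, with $\varphi(r)=0$ for $r\le0$. In that case $e$ has a degree $d\in\{2,4\}$ independent of $Q$, because the $\omega_i^0$ have distinct degrees.

**Lemma 2 (no bound pairs).** *For small $\eta$, no $H_Q$ has an eigenvector in $\ell^2$. Hence no nonzero cluster consists of two particles of distinct species.*

*Proof.* Suppose otherwise. For one ordered pair of species, take $\eta_n\to0$, $Q_n\to Q$, and eigenvectors $\varphi_n$ with eigenvalues $\lambda_n\to\lambda$. Let $Z$ be the shift $(Z\varphi)(r)=\varphi(r+1)$, and let $\mathcal P_n(z)=z^R(e^{(n)}(z)-\lambda_n)$, where $e^{(n)}$ is the corresponding symbol. By (5), $\mathcal P_n(Z)\varphi_n=0$.

Let $\mathcal Q_n$ be the monic factor of $\mathcal P_n$ containing its zeros in the open unit disc. By the symmetry of the zeros, $\deg\mathcal Q_n\le R$. Since $Z-z$ is injective on $\ell^2$ for $|z|\ge1$, we have $\mathcal Q_n(Z)\varphi_n=0$. We may therefore normalise $\sum_{r\le R}|\varphi_n(r)|^2=1$.

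Along a subsequence, $\mathcal Q_n\to\mathcal Q$ with constant degree, and $\varphi_n\to\varphi\neq0$ pointwise. The limit satisfies $\mathcal Q(Z)\varphi=0$ and $(H_Q-\lambda)\varphi=0$ with $\eta=0$.

The limit of $\mathcal P_n$ is $z^{R-d}\tilde{\mathcal P}$ with $\tilde{\mathcal P}(0)\ne0$. By Hurwitz's theorem, $\mathcal Q=z^{R-d}\tilde{\mathcal Q}$ with $\deg\tilde{\mathcal Q}\le d$. Extend $\varphi$ by zero to $r=1-d,\dots,0$. Then $\tilde{\mathcal P}(Z)\varphi=0$ on $r\ge1-d$.

The sequence $\tilde{\mathcal Q}(Z)\varphi$ solves the same recurrence and vanishes for large $r$. As $\tilde{\mathcal P}(0)\neq0$, it vanishes for all $r\ge1-d$. So $\varphi$ solves a monic recurrence of order at most $d$ with $d$ initial zeros. Thus $\varphi=0$, a contradiction. ∎

## 4. Proof of Theorem A

Define wave operators from $\ell^2(\mathbb Z^3)$ to $\ell^2(X)$ by
$$W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}1_Xe^{-it\varepsilon(D)} .$$
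To see that they exist, note that the momenta at which $v_1,v_2,v_3$ are pairwise distinct form an open set of full measure. Let $\hat\phi$ be smooth and compactly supported in this set. By non-stationary phase, $e^{-it\varepsilon(D)}\phi$ is $O(|t|^{-\infty})$ in norm within any bounded distance of the planes $x_i=x_j$. Cook's argument and (H1) give the limits.

The same estimate shows that $W_\pm$ are partial isometries. Their initial spaces consist of the functions with momenta in
$$O_+=\{v_1<v_2<v_3\},\qquad O_-=\{v_1>v_2>v_3\},$$
respectively. They intertwine $(\varepsilon(D),D_1+D_2+D_3)$ with $(H,P)$.

**Proposition 3.** *For small $\eta$, every $\Psi\in\mathcal H_I$ with absolutely continuous joint spectral measure is orthogonal to $\mathcal H^{\rm out}$.*

*Proof.* For $\eta=0$,
$$v_1=\tfrac45\big(\cos2k_1+\tfrac12\big)^2-\tfrac35\ge-\tfrac35,\qquad v_2=\cos k_2,\qquad v_3\le\tfrac15 .$$
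On $O_+$ this forces $|\cos k_2|\le\frac35$, so $|\sin k_2|\ge\frac45$ and
$$|\varepsilon(k)|\ge\tfrac45-\tfrac12-\tfrac1{10}=\tfrac15 .$$
These bounds vary continuously with $\eta$. For small $\eta$ we get $|\varepsilon|\ge\frac1{10}$ on $O_+$, and hence $\operatorname{Ran}W_+\perp\mathcal H_I$.

A vector (2) can overlap with $\Psi$ only if it contains exactly one particle of each species. There are three cases.

- If $n=1$, the spectral measure of $\phi_1$ is carried by a graph, which is a null set. So $\phi_1\perp\Psi$.
- If $n=2$, one factor vanishes by Lemma 2.
- If $n=3$, label the factors by species. The component of (2) in $\ell^2(X)$ converges to $W_+(\phi_1\otimes\phi_2\otimes\phi_3)$, which is orthogonal to $\Psi$. ∎

For $\eta=0$ and $k=0$ we have $\varepsilon=0$ and $v=(\frac65,1,\frac15)$. So for small $\eta$, a neighbourhood of $k=0$ lies in $O_-\cap\varepsilon^{-1}(I)$. Take nonzero $\phi_i$ with smooth Fourier transforms supported near $0$, and set
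$$\Psi=W_-(\phi_1\otimes\phi_2\otimes\phi_3).$$
Then $\Psi\in\mathcal H_I$ and $\|\Psi\|=\prod_i\|\phi_i\|$. As $t\to-\infty$, the freely evolved product concentrates in $X$. By (3), $\Psi$ is therefore an incoming Haag–Ruelle state.

The map $k\mapsto(\varepsilon(k),k_1+k_2+k_3)$ is a submersion on $O_-$, so $\Psi$ has absolutely continuous joint spectral measure. Proposition 3 gives $\Psi\perp\mathcal H^{\rm out}$. These vectors span an infinite-dimensional space, which proves Theorem A. ∎

## 5. The bouncing channel: proof of Theorem B

### 5.1 A closed orbit of momenta

For $i=1,3$ we have $\omega_i^0(k-s)-\omega_i^0(k)=-\beta_i(k,s)\sin s$, where
$$\beta_1=\tfrac45\cos(2k-s)+\tfrac25\cos(4k-2s)\cos s,\qquad\beta_3=\tfrac15\cos(2k-s).$$
Note that $|\beta_1(\frac\pi2,s)|=\frac15|4\cos^3s-6\cos s|\le\frac{2\sqrt2}5<1$.

Write $u(p)=(\omega_1^0)'(p)$ and $w(q)=(\omega_3^0)'(q)$. Fix $p_0\ne\frac\pi2$ close to $\frac\pi2$ and $q_0\ne0$ close to $0$, so that:

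- $\sup_s|\beta_1(p_0,s)|<1$;
- $u'(p_0)\ne0$ and $w'(q_0)\ne0$;
- $u(p_0)$ and $w(q_0)$ are within $\frac1{100}$ of $-\frac25$ and $\frac15$, respectively;
- $\omega_1^0(p_0)+\omega_3^0(q_0)\in I$.

From now on $\alpha=(p,q)$ ranges over a small closed disc $A$ centred at $(p_0,q_0)$, and $\eta$ is small.

We look for $p',q',K$ such that the four momenta
$$k^0=(p,K-p-q,q),\qquad k^1=(p,K-p-q',q'),$$
$$k^2=(p',K-p'-q',q'),\qquad k^3=(p',K-p'-q,q)$$
have the same energy $E=\varepsilon(k^j)$. For $\eta=0$, a solution is $p'=p-\pi$, $q'=q+\pi$, $K=p+q$. Its energy is $\omega_1^0(p)+\omega_3^0(q)$, and its velocities are
$$v^j:=v(k^j)=(u,(-1)^j,w).$$
The variations of the four energies with respect to $(p',q',K)$ are
$$\delta K,\qquad-\delta K+(1+w)\delta q',\qquad\delta K-(1-u)\delta p'-(1-w)\delta q',\qquad-\delta K+(1+u)\delta p' .$$
If they are equal, then $\delta q'=\frac{2\delta K}{1+w}$, $\delta p'=\frac{2\delta K}{1+u}$ and $\big(\frac{1-u}{1+u}+\frac{1-w}{1+w}\big)\delta K=0$. So all variations vanish.

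The implicit function theorem now gives $k^j,E,K$ as smooth functions of $(\alpha,\eta)$. We extend the index $j$ periodically. The four sets $k^j(A)\subset\mathbb T^3$ are disjoint, and $E(A)\subset I$. The map $\alpha\mapsto(E,K)$ has nonzero Jacobian, equal to $u-w$ when $\eta=0$.

Define gap functions $\rho_j$ and projections $x\mapsto\bar x$ onto the walls $\Gamma_j=\ker\rho_j$ by
$$j\text{ even}:\quad\rho_j(x)=x_2-x_1,\quad\bar x=(x_2,x_2,x_3);$$
$$j\text{ odd}:\quad\rho_j(x)=x_3-x_2,\quad\bar x=(x_1,x_2,x_2).$$
Then
$$k^{j-1}\cdot y=k^j\cdot y\quad(y\in\Gamma_j),\qquad\rho_j(v^{j-1})<0<\rho_j(v^j).\tag{6}$$
So $k^{j-1}\to k^j$ is a two-body collision at $\Gamma_j$.

### 5.2 Total reflection

For $\gamma>0$, let $\mathcal B$ be the Banach space of sequences with $\sup_{r\ge1}e^{\gamma r}|\zeta(r)|<\infty$.

**Lemma 4.** *There are $\gamma>0$ and smooth maps $\sigma_j:A\to\mathbb C$, $\zeta_j:A\to\mathcal B$ such that*
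$$\psi_j(x)=e^{ik^{j-1}\cdot x}+\sigma_je^{ik^j\cdot x}+e^{ik^j\cdot\bar x}\zeta_j(\alpha,\rho_j(x))$$
*satisfies $(H-E)\psi_j=0$ at every $x\in X$ with $\rho_{j+1}(x)\ge R$. Moreover,*
$$|\sigma_j|^2=|\rho_j(v^{j-1})|\,/\,|\rho_j(v^j)|.\tag{7}$$

*Proof.* By (H2), on functions $e^{ik^j\cdot\bar x}\varphi(\rho_j(x))$ the equation becomes $(H_Q-\lambda)\varphi=0$, where $Q$ and $\lambda$ are the momentum and energy of the colliding pair. (Using the right-hand particle of the pair as reference point only translates $\xi$.) The two plane waves become $z_-^r$ and $z_+^r$, with $|z_\pm|=1$ and $e(z_\pm)=\lambda$.

The sequences $(H_Q-\lambda)z_\pm^r$ are supported in $r<R$. Hence
$$\mathcal L:\mathbb C\oplus\mathcal B\to\mathcal B,\qquad\mathcal L(\sigma,\zeta)=(H_Q-\lambda)(\sigma z_+^r+\zeta)$$
is bounded and depends smoothly on $(\alpha,\eta)$. If it is invertible, we take $(\sigma_j,\zeta_j)=-\mathcal L^{-1}(H_Q-\lambda)z_-^r$. It suffices to prove invertibility at $\eta=0$, $\alpha=(p_0,q_0)$.

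There, transferring momentum $s$ from the outer particle $i$ to particle $2$ changes the energy by $(\pm1-\beta_i)\sin s$. Since $|\beta_i|<1$, the only zeros of $e-\lambda$ on the unit circle are $z_\pm$, and both are simple. So there are $d-1$ zeros inside the circle, counted with multiplicity. Choose $\gamma$ so that they have modulus less than $e^{-\gamma}$, for all four $j$.

Let $\mathcal V$ be the $d$-dimensional solution space of the recurrence whose characteristic roots are $z_+$ and these inner zeros. On $r\ge1$, its elements have the form $\sigma z_+^r+\zeta$ with $\zeta\in\mathcal B$. Arbitrary values at $r=1-d,\dots,0$ determine a unique element of $\mathcal V$.

*Injectivity.* Suppose $\mathcal L(\sigma,\zeta)=0$, and extend $\sigma z_+^r+\zeta$ by zero to these $d$ points. It solves the constant-coefficient recurrence, so it is an exponential polynomial. Its behaviour at infinity places it in $\mathcal V$. Hence it vanishes.

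*Surjectivity.* Extend a given element of $\mathcal B$ by zero to $\mathbb Z$. Since $e-\lambda$ has no zero on $|z|=e^{-\gamma}$, convolution with the Laurent coefficients of $1/(e-\lambda)$ on that circle gives a whole-line solution that is $O(e^{-\gamma r})$. Add the element of $\mathcal V$ that cancels its values at the $d$ points.

*Flux.* Let $\varphi=z_-^r+\sigma_jz_+^r+\zeta_j$. Since $H_Q$ is Hermitian and $\lambda$ is real, for every $L$,
$$\operatorname{Im}\sum_{r\le L<r'}\overline{\varphi(r)}\,H_Q(r,r')\,\varphi(r')=0 .$$
Take the Cesàro limit in $L$. The cross terms and the terms containing $\zeta_j$ disappear. A wave $e^{i\xi r}$ contributes
$$\operatorname{Im}\sum_{n>0}ne_ne^{in\xi}=-\tfrac12\tfrac{d}{d\xi}e(e^{i\xi}).$$
This derivative is the relative velocity of the pair. Thus $\rho_j(v^{j-1})+|\sigma_j|^2\rho_j(v^j)=0$. ∎

### 5.3 Rays

Consider the set
$$L_j(\alpha)=\{y\in\mathbb R^3:\ \partial_pk^j\cdot y=\partial_pE,\ \ \partial_qk^j\cdot y=\partial_qE\}.$$
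For $\eta=0$ it is the line $y_1=u(p)$, $y_3=w(q)$. So for small $\eta$ it is a line transversal to both walls. Differentiating $\varepsilon(k^j)=E$ shows that $v^j\in L_j$.

By (6), $L_{j-1}$ and $L_j$ meet $\Gamma_j$ at the same point $y^j(\alpha)$. The points $y^j,y^{j+1},v^j$ all lie on $L_j$, and
$$y^{j+1}=v^j+e^{-\ell_j}(y^j-v^j)\quad\text{with }\ell_j(\alpha)>0 .$$
Indeed, for $\eta=0$ we have $e^{\ell_j}=\frac{1-u}{1-w}$ for even $j$ and $e^{\ell_j}=\frac{1+w}{1+u}$ for odd $j$.

Put $\theta_0=0$, $\theta_{j+1}=\theta_j+\ell_j$, $\ell=\theta_4$, and
$$Y_j(\alpha,\theta)=v^j+e^{\theta_j-\theta}(y^j-v^j)\in L_j(\alpha),\qquad\theta_j-1\le\theta\le\theta_{j+1}+1 .$$
For $\eta=0$, the map $Y_j$ is an embedding into $\mathbb R^3$: its outer components are $u(p)$ and $w(q)$, and its middle component has nonzero $\theta$-derivative. By compactness it remains an embedding for small $\eta$.

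On its image, $y_3-y_1>\frac12$. The point $Y_j(\alpha,\theta)$ lies in the chamber $\{y_1\le y_2\le y_3\}$ exactly when $\theta_j\le\theta\le\theta_{j+1}$.

For fixed $(\alpha,\theta)$, the curve $t\mapsto tY_j(\alpha,\theta+\log t)$ is a straight line with velocity $v^j$. These segments join at the walls to form the bouncing trajectories. Along them, $x/t$ is periodic in $\log t$ with period $\ell(\alpha)$.

Let $J_j=|\det\partial Y_j/\partial(\alpha,\theta)|$. For $i\in\{j-1,j\}$ we have $Y_i(\alpha,\theta_j(\alpha))=y^j$ and $\partial_\theta Y_i=v^i-Y_i$. So at $\theta=\theta_j$,
$$J_i=|\det(\partial_py^j,\ \partial_qy^j,\ v^i-y^j)| .$$
The functional $\det(\partial_py^j,\partial_qy^j,\cdot)$ vanishes on $\Gamma_j$, so it is a multiple of $\rho_j$. With (7), this gives
$$J_{j-1}=|\sigma_j|^2J_j\quad\text{at }\theta=\theta_j.\tag{8}$$

### 5.4 The wave operator

Define phases by $c_0=1$ and $c_j=c_{j-1}\sigma_j/|\sigma_j|$. Let $\mathcal D$ be the space of smooth functions on $A\times\mathbb R$ that vanish for $\alpha$ near $\partial A$ and satisfy
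$$c_4(\alpha)f(\alpha,\theta+\ell(\alpha))=f(\alpha,\theta).$$
Let $\mathcal K$ be its completion in the norm $\|f\|^2=\int_A\int_0^{\ell}|f|^2\,d\theta\,d\alpha$. We write $\|f\|_{C^2}$ for the $C^2$ norm on $\{0\le\theta\le\ell\}$.

Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,-\frac23]$ and $\chi=1$ on $[-\frac13,\infty)$. For $f\in\mathcal D$ and $x/t=Y_j(\alpha,\theta)$, set
$$S_j(t,x)=k^j(\alpha)\cdot x-tE(\alpha),$$
$$a_j(t,x)=t^{-3/2}\,\chi(\theta-\theta_j)\chi(\theta_{j+1}-\theta)\,c_jJ_j^{-1/2}\,f(\alpha,\theta-\log t).$$
Let $U_j=a_je^{iS_j}$, extended smoothly by zero. The condition defining $\mathcal D$ gives $U_{j+4}=U_j$. By (6) and (8),
$$U_j(t,x)=\sigma_j(\alpha)\,U_{j-1}(t,x)\quad\text{when }x/t=y^j(\alpha).\tag{9}$$
Define boundary layers by
$$V_j(t,x)=U_{j-1}(t,\bar x)\,\zeta_j(\alpha,\rho_j(x))\quad\text{when }\bar x/t=y^j(\alpha),$$
and $V_j=0$ otherwise.

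**Proposition 5.** *For $f\in\mathcal D$, the limit $Wf=\lim_{t\to\infty}e^{itH}1_X\sum_{j=0}^3U_j(t)$ exists, and*
$$\Big\|e^{-itH}Wf-1_X\sum_{j=0}^3U_j(t)\Big\|\le C\|f\|_{C^2}\,t^{-1/2}\log t\qquad(t\ge t_0).\tag{10}$$
*The constants $C$ and $t_0$ depend on $f$ only through its support in $\alpha$.*

*Proof.* Normalise $\|f\|_{C^2}=1$. Iterating the condition defining $\mathcal D$ gives $|\partial^\mu f|\le C(1+|\theta|)^{|\mu|}$ for $|\mu|\le2$. Therefore
$$|\partial_{t,x}^\mu a_j|\le Ct^{-3/2-|\mu|}(\log t)^{|\mu|}\qquad(|\mu|\le2).$$
By homogeneity, $|\partial^\mu_{t,x}S_j|\le C_\mu t^{1-|\mu|}$ for all $\mu$. We estimate $(i\partial_t-H)\Phi$ for $\Phi=1_X\sum_{j=0}^3(U_j+V_j)$.

*Step 1: the free equation.* Since $x/t\in L_j(\alpha)$, the expression $k^j\cdot x-tE$ is stationary in $\alpha$. Hence $\nabla_xS_j=k^j$ and $\partial_tS_j=-E=-\varepsilon(k^j)$.

The operator $\varepsilon(D)$ is a finite combination of shifts. Taylor expansion gives
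$$(i\partial_t-\varepsilon(D))U_j=ie^{iS_j}\Big(\partial_ta_j+v^j\cdot\nabla a_j+\tfrac12(\operatorname{div}v^j)\,a_j\Big)+O(t^{-7/2}\log^2t),$$
where $v^j$ is regarded as a function of $(t,x)$ through $\alpha$.

The flow lines of $v^j$ are $x=tY_j(\alpha,\theta'+\log t)$, and the map $(\alpha,\theta')\mapsto x$ has Jacobian $t^3J_j$. Near the chamber the cutoffs equal $1$, so $(t^3J_j)^{1/2}a_j$ is constant along flow lines. By Liouville's formula, the bracket vanishes for $x\in X$.

*Step 2: freezing coefficients.* Fix $x\in X$ with $\bar x/t=y^j(\alpha)$, and put $\nu=U_{j-1}(t,\bar x)e^{-ik^j\cdot\bar x}$. Keep $\alpha$ and $\nu$ fixed. For $x'\in X$ within bounded distance of $x$, the derivative bounds and the smoothness of $\zeta_j:A\to\mathcal B$ give
$$V_j(t,x')=\nu\,e^{ik^j\cdot\bar x'}\zeta_j(\alpha,\rho_j(x'))+O\big(t^{-5/2}\log t\;e^{-\gamma\rho_j(x)}\big).$$
With the same error, $i\partial_tV_j=EV_j$ at $x$.

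If in addition $\rho_j(x)<R$, then (9) gives
$$(U_{j-1}+U_j+V_j)(t,x')=\nu\,\psi_j(x')+O(t^{-5/2}\log t).$$
Again $i\partial_t$ acts on this sum as multiplication by $E$, up to the same error.

*Step 3: points with both gaps at least $R$.* By (H1), Step 1 controls the $U_j$. The two plane waves in $\psi_j$ solve $(H-E)\psi=0$ at $x$, and so does $\psi_j$. Hence so does the frozen boundary layer. Step 2 gives
$$(i\partial_t-H)V_j=O\big(t^{-5/2}\log t\;e^{-\gamma\rho_j(x)}\big).$$

*Step 4: points with a gap less than $R$.* Suppose $x_2-x_1<R$; the other case is the same. If any of the terms is nonzero near $x$, then $x_3-x_2\ge t/3$ for large $t$. The layers $V_1,V_3$ vanish near $x$, so there
$$\Phi=(U_3+U_0+V_0)+(U_1+U_2+V_2).$$
By Step 2 and Lemma 4, $(i\partial_t-H)\Phi=O(t^{-5/2}\log t)$ at $x$.

*Step 5: summation.* The errors of Step 1 occur at $O(t^3)$ points. The other errors decay exponentially in $\rho_j(x)$ and occur for $O(t^2)$ values of $\bar x$. Thus
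$$\|(i\partial_t-H)\Phi(t)\|=O(t^{-2}\log^2t)+O(t^{-3/2}\log t).$$
This is integrable, so $e^{itH}\Phi(t)$ converges at the rate $t^{-1/2}\log t$. Finally, $\|1_XV_j(t)\|=O(t^{-1/2})$, which gives (10). ∎

### 5.5 Observables in the channel

Let $M=\{(\alpha,\theta):\alpha\in A,\ \theta\in\mathbb R/\ell(\alpha)\mathbb Z\}$. It is the union of four legs $M_j=\{\theta_j\le\theta<\theta_{j+1}\}$. A *symbol* is a function $G$ on $M$ whose restriction to each $M_j$ has a continuous extension $G^{(j)}$ to the closed leg. Let $Y$ and $k$ be the vector-valued symbols equal to $Y_j$ and $k^j$ on $M_j$.

For fixed $f\in\mathcal D$, put
$$G_t(\alpha,\theta)=G(\alpha,\theta+\log t),\qquad\Phi^G(t)=1_X\sum_{j=0}^3G^{(j)}\big(Y_j^{-1}(x/t)\big)\,U_j(t,x).$$

**Lemma 6.** *The following hold as $t\to\infty$, with vector errors measured in $\ell^2(\mathbb Z^3)$.*

1. *For continuous $F$ on $\mathbb R^3$ and $g$ on $\mathbb T^3$, we have $F(x/t)\Phi^G=\Phi^{F(Y)G}$ and $g(D)\Phi^G=\Phi^{g(k)G}+o(1)$.*
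2. *$\|\Phi^G(t)\|^2=\|G_tf\|^2+o(1)$. In particular, $W$ extends to an isometry $\mathcal K\to\ell^2(X)$.*
3. *$e^{-itH}W(G_tf)=\Phi^G(t)+o(1)$.*

*Proof.* We use repeatedly that the part of $U_j$ within bounded distance of the walls has norm $O(t^{-1/2})$. Indeed, it consists of $O(t^2)$ values of size $O(t^{-3/2})$.

(1) The first identity is the definition. A shift by $n\in\mathbb Z^3$ multiplies $U_j$ by $e^{in\cdot k^j}$, up to $O(t^{-5/2}\log t)$ pointwise. It changes the factor $G^{(j)}$ by $o(1)$ uniformly, and changes $1_X$ only near the walls. This proves the second identity for trigonometric polynomials. Uniform approximation gives the general case.

(2) The sets $k^j(A)$ are disjoint. Applying (1) to each leg, with $g$ separating these sets, shows that the four summands of $\Phi^G$ are asymptotically orthogonal.

The squared norm of each summand is a Riemann sum of mesh $1/t$ in the variable $y=x/t$. The integrand is bounded. Its oscillation on interior cells tends to zero uniformly, since the derivatives of $f(\alpha,\theta-\log t)$ are $O(\log t)$. Changing variables by $Y_j$ cancels the factor $J_j^{-1}$ and leaves
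$$\int_{M_j}|G(\alpha,\theta)|^2\,|f(\alpha,\theta-\log t)|^2\,d\alpha\,d\theta+o(1).$$
Sum over $j$ and use the periodicity of $|f|$. The case $G=1$ gives $\|Wf\|=\|f\|$.

(3) If $G$ is smooth on $M$, then $G_tf\in\mathcal D$ and $\|G_tf\|_{C^2}=O(\log^2t)$. At time $t$, the sum $1_X\sum_jU_j$ built from $G_tf$ is exactly $\Phi^G(t)$. So the claim follows from (10).

In general, approximate $G$ in $L^2(M)$ by a smooth $G'$. By (2), each side changes by at most $\|f\|_\infty\|G-G'\|_{L^2(M)}+o(1)$. ∎

### 5.6 End of the proof

Set $\mathcal H_{\rm b}=\operatorname{Ran}W$.

**Parts (a) and (b).** By (H1), the estimate near the walls, and Lemma 6,
$$H\Phi^1=\varepsilon(D)\Phi^1+o(1)=\Phi^E+o(1),\qquad e^{iP}\Phi^1=\Phi^{e^{iK}}+o(1).$$
Hence $HW=WE$ and $e^{iP}W=We^{iK}$. Since $E(A)\subset I$, we have $\mathcal H_{\rm b}\subset\mathcal H_I$. Since $\alpha\mapsto(E,K)$ has nonzero Jacobian, the joint spectral measure is absolutely continuous. Proposition 3 now gives (a).

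Part (b) follows from (10), the estimate near the walls, and the density of $\mathcal D$.

**Detector asymptotics.** Give $C_t(i,g,h)$ the symbol $h(Y^{[i]})\,|g(k_i)|^2$, where $Y^{[i]}$ is the $i$-th component of $Y$. Let $\mathcal C_t$ be a finite product of such detectors, and let $G$ be the product of their symbols. By (4) and Lemma 6,
$$\boxed{\ \|\mathcal C_tWf-W(G_tf)\|\to0\ }\tag{11}$$
for $f\in\mathcal D$. By uniform boundedness, this holds for all $f\in\mathcal K$.

Suppose that $f\ne0$ and $\mathcal C_tWf$ converges in norm. Then $\|(G_{te^s}-G_t)f\|^2\to0$ for every $s$. Average over $\log t\in[0,L]$ and let $L\to\infty$. Periodicity and dominated convergence give
$$\int_M|f(\alpha,\theta)|^2\left(\frac1{\ell}\int_0^{\ell}|G(\alpha,\theta'+s)-G(\alpha,\theta')|^2\,d\theta'\right)d\alpha\,d\theta=0 .$$
Using all rational $s$, we conclude that $G(\alpha,\cdot)$ is almost everywhere constant for some $\alpha\in A$. It remains to exclude this in (c) and (d).

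**Part (c).** Here $G=h(Y^{[2]})$. On the leg $M_0$, the component $Y^{[2]}$ moves continuously from about $-\frac25$ to about $\frac15$, for every $\alpha$. It covers $[-\frac1{10},\frac1{10}]$, so $G(\alpha,\cdot)$ is not almost everywhere constant.

**Part (d).** Choose the functions as follows.

- $h_1$ and $h_3$ equal $1$ near $u(p_0)$ and $w(q_0)$, respectively, and are supported within $\frac1{20}$ of these points.
- $h_2\ne0$ is supported in $[-\frac1{10},\frac1{10}]$.
- $g_1,g_2,g_3$ equal $1$ near $p_0,0,q_0$, respectively, and have small disjoint supports.

For $A$ and $\eta$ small enough, $G=h_2(Y^{[2]})$ on $M_0$ and $G=0$ on the other legs. Again $G(\alpha,\cdot)$ is not almost everywhere constant for any $\alpha$. This proves Theorem B. ∎

## 6. Proof of Theorem C

In the first model, the period $\ell(\alpha)$ varies with $\alpha$, so the oscillations can cancel in expectation values. We now make the period rigid, using Feynman's clock construction [F].

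The site states are $\circ$, a marker $\bullet$, and four heads $\triangleright_\sigma,\triangleleft_\sigma$ with $\sigma=\pm$. Let $\mathsf T$ be the sum, over all positions, of the local operators implementing the following rules:
$$\begin{aligned}
\triangleright_\sigma\,\circ&\ \mapsto\ \circ\,\triangleright_\sigma, &\qquad \circ\,\triangleleft_\sigma&\ \mapsto\ \triangleleft_\sigma\,\circ,\\
\triangleright_\sigma\bullet\circ&\ \mapsto\ \circ\triangleleft_\sigma\bullet, & \circ\bullet\triangleleft_\sigma&\ \mapsto\ \bullet\triangleright_\sigma\circ,\\
\triangleright_\sigma\bullet\bullet&\ \mapsto\ \bullet\triangleleft_{-\sigma}\bullet, & \bullet\bullet\triangleleft_\sigma&\ \mapsto\ \bullet\triangleright_{-\sigma}\bullet .
\end{aligned}$$
Put
$$H=100\,N_{\rm heads}+160\,N_{\rm markers}-\tfrac12(\mathsf T+\mathsf T^*).$$
Both particle numbers are conserved, and by the Schur test the last term is bounded by $N_{\rm heads}$. So the empty configuration is a gapped ground state. The single heads form an isolated mass shell $100-\cos k$, of multiplicity four.

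Define $B$ as in §2, from $b=|\circ\rangle\langle\triangleright_+|_0$ and mass $100$. On states with one head, $B^*B=b^*b$.

**The orbit.** A configuration with one head matches exactly one left-hand side and exactly one right-hand side of the rules. So $\mathsf T$ permutes these configurations. Consider
$$c(g,\sigma)=\bullet\ \circ^{\,g}\ \bullet\ \triangleleft_\sigma\ \bullet,\qquad g\ge1,$$
with all other sites empty.

The head shuttles between the last two markers and pushes one of them outward at each bounce. When there are $m$ empty sites between these markers, a crossing and the following bounce take $m+1$ steps. The bounces on the left occur at even $m$. At $m=2g$ the middle marker has reached the left one. The last rule then produces the mirror image of $c(2g,-\sigma)$, up to translation. This phase takes
$$\sum_{m=0}^{2g}(m+1)=(2g+1)(g+1)$$
steps.

Let $c_n=\mathsf T^nc(1,+)$. The rules are mirror symmetric, so phase $j\ge0$ has $g=2^j$ and sign $(-1)^j$. It occupies the steps $n_j\le n<n_{j+1}$, where
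$$n_j=\sum_{i<j}(2^{i+1}+1)(2^i+1)=\big(\tfrac23+o(1)\big)4^j .$$
The outer markers only move outward, so for $n\ge1$ all particles of $c_n$ lie within $O(\sqrt n)$ of the origin. The diameter is unbounded, so the orbit is not periodic. Thus the $c_n$, $n\in\mathbb Z$, span a copy of $\ell^2(\mathbb Z)$ on which $H=580-\cos D$.

**The state.** Let $\Psi_1$ be a unit vector in this copy, with smooth Fourier transform supported where $\sin\xi\ge0.9$. By non-stationary phase, $e^{-itH}\Psi_1$ is supported in $0.85\,t\le n\le1.05\,t$, up to $o(1)$ in norm.

The mirror map commutes with $\mathsf T$ and sends the orbit to a different orbit. Otherwise it would send $c_0$ to some $c_n$. Then $n\ne0$, because the head changes direction, and $c_{2n}=c_0$, contradicting aperiodicity.

Let $\Psi_2$ be the mirror image of $\Psi_1$, and let $\Psi=(\Psi_1+\Psi_2)/\sqrt2$. The operator $b^*b$ is diagonal in the configuration basis. If $c_n$ has sign $+$, exactly one of $c_n$ and its mirror image contains $\triangleright_+$. If it has sign $-$, neither does. The head lies at $x=O(\sqrt t)$, so $h(x/t)\to1$. Hence
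$$\langle\Psi,C_t\Psi\rangle=\frac12\sum_{n:\ c_n\text{ has sign }+}|\langle c_n,e^{-itH}\Psi_1\rangle|^2+o(1).$$

For $4^j\le t\le\frac52\,4^j$ and large $j$, the interval $[0.85\,t,1.05\,t]$ lies in $[n_j,n_{j+1})$. On these time intervals, the expectation tends uniformly to $\frac12$ for even $j$ and to $0$ for odd $j$. This gives the lower and upper limits.

At $T=\frac52\,4^j$, the time average is at least $0.3-o(1)$ for even $j$ and at most $0.2+o(1)$ for odd $j$. So it diverges too. ∎

## 7. Scope of the results

**Three-body form.** Take $\eta=0$. On $\ell^2(\mathbb Z^3)$, let $V_{12}$ subtract from $\varepsilon(D)$ the hops that change $\operatorname{sgn}(x_2-x_1)$, and define $V_{23}$ likewise. These are bounded, finite-range, translation-invariant pair interactions. The operator $\varepsilon(D)+V_{12}+V_{23}$ leaves $\ell^2(X)$ invariant and equals our $H$ there. So the example is also a lattice three-body Hamiltonian with pair interactions, although these are not multiplication operators.

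**What is not claimed.** Theorems A and B use one-dimensional motion and the conservation of particle order. They do not decide completeness for the Ising model, for generic interactions that allow transmission, or for relativistic theories. We also do not claim that $\mathcal H_{\rm b}$ exhausts the missing states. The results do show that finite range, a gap, a product ground state and isolated analytic mass shells imply neither asymptotic completeness, nor unitarity of scattering, nor convergence of detectors.

## References

[AB] F. Auil, J. C. A. Barata, Scattering and bound states in Euclidean lattice quantum field theories, *Ann. Henri Poincaré* 2 (2001).

[AH] H. Araki, R. Haag, Collision cross sections in terms of local observables, *Commun. Math. Phys.* 4 (1967).

[BDN] S. Bachmann, W. Dybalski, P. Naaijkens, Lieb–Robinson bounds, Arveson spectrum and Haag–Ruelle scattering theory for gapped quantum spin systems, *Ann. Henri Poincaré* 17 (2016); arXiv:1412.2970.

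[BS] M. Breeling, A. Soffer, Three-body dispersive scattering, arXiv:1901.09438.

[CS] Y. Colin de Verdière, L. Saint-Raymond, Attractors for two-dimensional waves with homogeneous Hamiltonians of degree 0, *Comm. Pure Appl. Math.* 73 (2020).

[D] W. Dybalski, Asymptotic observables in gapped quantum spin systems, *Commun. Math. Phys.* 357 (2018).

[DG] W. Dybalski, C. Gérard, Towards asymptotic completeness of two-particle scattering in local relativistic QFT, *Commun. Math. Phys.* 326 (2014); A criterion for asymptotic completeness in local relativistic QFT, *ibid.* 332 (2014).

[DWZ] S. Dyatlov, J. Wang, M. Zworski, Mathematics of internal waves in a 2D aquarium, arXiv:2112.10191.

[F] R. P. Feynman, Quantum mechanical computers, *Found. Phys.* 16 (1986).

[Gr] G. M. Graf, Asymptotic completeness for $N$-body short-range quantum systems: a new proof, *Commun. Math. Phys.* 132 (1990).

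[GS] G. M. Graf, D. Schenker, 2-magnon scattering in the Heisenberg model, *Ann. Inst. H. Poincaré Phys. Théor.* 67 (1997).

[K] J. Kruse, Mourre theory and asymptotic observables in local relativistic quantum field theory, arXiv:2311.18680.

[ML] L. R. M. Maas, F.-P. A. Lam, Geometric focusing of internal waves, *J. Fluid Mech.* 300 (1995).

[Mo] G. T. Moore, Quantum theory of the electromagnetic field in a variable-length one-dimensional cavity, *J. Math. Phys.* 11 (1970).

[RS] M. Reed, B. Simon, *Methods of Modern Mathematical Physics III: Scattering Theory*, Academic Press, 1979.

[SS] I. M. Sigal, A. Soffer, The $N$-particle scattering problem: asymptotic completeness for short-range systems, *Ann. of Math.* 126 (1987).

[Y] D. Yafaev, New channels of scattering for three-body quantum systems with long-range potentials, *Duke Math. J.* 82 (1996).
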